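\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Iq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Res}{R}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}
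\newtheorem{eg}[equation]{Example}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}

\title[Polynomial parametrization]{Polynomial parametrization of isotropic arithmetic groups and quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integer solutions of a quadratic equation form a finite union of polynomial families whenever its quadratic part is nondegenerate and isotropic over~$\Q$. For every $n\ge3$, the Pythagorean $n$-tuples are the values of a single $n$-tuple of integer-valued polynomials.

These results come from a polynomial parametrization of the $S$-integer points of every isotropic, simply connected, absolutely almost simple group over a number field whose underlying variety is retract rational. This includes all noncocompact lattices $G(\Z)$ in $\Spin(n,1)$, $\SU(n,1)$, $\Sp(n,1)$ and $F_4^{-20}$, none of which is boundedly generated.
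\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Diophantine equation can sometimes be solved completely by listing polynomials whose values at integers are exactly the solutions. We are concerned with deciding when this can be done.

\begin{defn}\label{FamilyDefn}
Let $\OO$ be the ring of $S$-integers of a number field~$K$, where $S$ is a finite set of places containing the archimedean ones. A subset of $K^n$ is a \emph{polynomial image} if it has the form $\varphi(\OO^m)$, for some $\varphi\in K[x_1,\dots,x_m]^n$. It is a \emph{polynomial family} if $\varphi$ can be chosen with coefficients in~$\OO$.
\end{defn}

A polynomial image that lies in $\OO^n$ is a finite union of polynomial families. Indeed, if $q$ is a common denominator of the coefficients, then $\varphi(a+qx)$ has coefficients in~$\OO$ for each $a\in\OO^m$.

Skolem \cite{Sk} asked in 1938 whether $\SL(2,\Z)$ is a polynomial family. Vaserstein \cite{Va} proved that it is, and Larsen and Nguyen \cite{LN} did the same for $\SL_2$ over imaginary quadratic rings of integers. In higher rank, parametrizations come from bounded generation by unipotent subgroups, where that is known. Lattices of rank one are never boundedly generated. As far as we know, the only ones that have been parametrized are those coming from~$\SL_2$. The following theorem makes no assumption on the rank. (It is proved in \S\ref{MainSect}.)

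\begin{thm}\label{Main}
Suppose
\begin{itemize}
\item $\OO$ is the ring of $S$-integers of a number field~$K$,
\item $G\subseteq\SL_n$ is a simply connected, absolutely almost simple $K$-group that is isotropic over~$K$, and
\item[\textup{(KT)}] for every field $k\supseteq K$, the group $G(k)$ is generated by unipotent elements.
\end{itemize}
Then:
\begin{enumerate}
\item every congruence subgroup of $G(\OO)$ has a subgroup of finite index that is a polynomial family, and
\item $G(\OO)$ is a polynomial image.
\end{enumerate}
\end{thm}

\begin{rem}\label{KTRem}\
\begin{enumerate}
\item The Kneser--Tits condition (KT) is equivalent to retract rationality of the variety~$G$ \cite[Thm.~5.9]{Gi}. It holds for quasi-split groups, for spin groups of isotropic quadratic forms, for special unitary groups of isotropic hermitian forms over a quadratic extension or a quaternion algebra (with its standard involution), and for isotropic groups of type~$F_4$. See \cite[\S6]{Gi}.
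\item Isotropy is necessary, unless $G(\OO)$ is finite (see \ref{Aniso}).
\item Some isotropic groups of higher rank fail (KT), for example $\SL(2,D)$ with $D$ a division algebra of degree~$4$. We do not treat them. No group of rank one is excluded, so in rank one the answer is complete.
\end{enumerate}
\end{rem}

\begin{cor}\label{RankOne}
Let $G\subseteq \SL_n$ be a simply connected, almost $\Q$-simple group of real rank one. Then $G(\Z)$ is a polynomial image if and only if $G(\R)/G(\Z)$ is not compact.
\end{cor}

Applying the theorem to spin groups settles the parametrization problem for quadratic equations. (See \S\ref{QuadSect}.)

\begin{thm}\label{Quad}
Let
\begin{itemize}
\item $f\in\Z[x_1,\dots,x_n]$ have degree~$2$, with nondegenerate quadratic part~$Q$, and
\item $\Sigma=\{\,x\in\Z^n\mid f(x)=0\,\}$.
\end{itemize}
Then:
\begin{enumerate}
\item $\Sigma$ is a finite union of polynomial families if and only if either $\Sigma$ is finite or $Q$ is isotropic over~$\Q$.
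\item If $f=Q$ is isotropic and $n\ge3$, then $\Sigma$ is a polynomial image.
\end{enumerate}
\end{thm}

\begin{eg}
For each $n\ge3$, the integer solutions of
$$x_1^2+\dots+x_{n-1}^2=x_n^2$$
are the values of one $n$-tuple of integer-valued polynomials. Frisch and Vaserstein \cite{FV1,FV2} proved this for $n\le6$. They also showed that, for $n=3$, one tuple with integer coefficients does not suffice.
\end{eg}

The proof of Theorem~\ref{Main} uses the method of Carter, Keller, and Paige, as presented by Morris \cite{Mor}. They deduce bounded generation, by compactness, from the fact that a subgroup has finite index over every ring satisfying certain first-order axioms. We replace elementary matrices by all polynomial matrices at once.
\begin{enumerate}
\item Let $A$ be an ultrapower of~$\OO$, and let $N\subseteq G(A)$ consist of the values over~$A$ of all polynomial maps to~$G$ that are defined over~$\OO$ and send $0$ to~$1$. By compactness, it suffices to show that $N$ has finite index (\S\ref{CpctSect}).
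\item Polynomial identities show that the analogue of the congruence kernel for~$N$ is central, even in rank one (\S\ref{CentralSect}).
\item The part of this kernel that matters is covered by subgroups of the form $\SL(2,L)$. The fields~$L$ vary, but have bounded degree. The Carter--Keller--Paige bound on Mennicke symbols depends only on the degree, so that part is finite (\S\ref{SL2Sect}).
\end{enumerate}
The argument gives no explicit bound on the number of parameters.

\begin{rem}
Steps (2) and~(3) follow the pattern of the Congruence Subgroup Problem \cite{BMS,Se}, and the use of small subgroups to control a central kernel is familiar from \cite{PrR}. Step~1 in the proof of Proposition~\ref{Central} is the patching argument of Quillen and Suslin \cite{Qu,Su}. We do not use \cite{Va} or \cite{LN}, whose proofs are also descended from work of Carter and Keller.

Vaserstein's paper treats various split groups and special quadratic equations as well. For earlier work on Skolem's question, see \cite{Za}, and for $\SL_2$ over function fields, see \cite{Ng}. Bounded generation in higher rank is studied in \cite{AM,ER,Mor,Ta}, among other places.
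\end{rem}

\section{Preliminaries}

Until the end of \S\ref{ProofSect}, $K$, $S$, $\OO$, and~$G$ are as in Theorem~\ref{Main}.

\subsection{Words}

\begin{notation}\
\begin{enumerate}
\item For a torsion-free $\OO$-algebra~$R$, put $G(R)=G(K\otimes R)\cap\SL(n,R)$.
\item Fix a nontrivial $K$-cocharacter $\lambda$ of~$G$. It grades the Lie algebra: $\g=\bigoplus_{j=-d}^d\g_j$, with $\g_d\ne0$.
\item Fix a basis $Y_1,\dots,Y_s$ of $\bigoplus_{j\ne0}\g_j$ that consists of homogeneous elements. Scale it so that $u_i(t)=\exp(tY_i)$ is in $G(\OO[t])$.
\item A \emph{word} is a polynomial map $w(t_1,\dots,t_m)=u_{i_1}(t_1)\cdots u_{i_m}(t_m)$.
\end{enumerate}
We apply statements such as ``$a\in\OO$'' to tuples coordinatewise.
\end{notation}

Over a field $k\supseteq K$, the values of words form a group. It contains the $k$-points of the unipotent radicals of two opposite proper parabolic subgroups, so it contains every unipotent element \cite[6.2]{BT}. Thus (KT) says that every element of $G(k)$ is a value of a word.

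\begin{lem}\label{Sections}
There are a word~$W$, in $m$ variables, and a finite set~$T$ of places outside~$S$, such that:
\begin{enumerate}
\item $G$ is covered by open $K$-subvarieties, over each of which $W$ has a section defined over~$K$.
\item If $v\notin S\cup T$, then $G$ is quasi-split over~$K_v$, and $G(\OO_v)=W(\OO_v^m)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (KT), the generic point of~$G$ is a value of a word. So that word has a section over a dense open set. Since $G(K)$ is Zariski dense, finitely many $G(K)$-translates of this set cover~$G$. The translating elements are values of words, so a suitable concatenation serves as~$W$.

(2) We may take the open sets to be $\{h_j\ne0\}$, with $\sum c_jh_j=1$ in $K[G]$. The sections are polynomials in the matrix entries and $1/h_j$. For almost all~$v$, every coefficient involved is $v$-integral. For such~$v$, each $g\in G(\OO_v)$ makes some $h_j(g)$ a unit, so $g\in W(\OO_v^m)$. Also, $G$ is quasi-split at almost all places \cite[Thm.~6.7]{PlR}.
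\end{proof}

\subsection{Ultrapowers and compactness}\label{CpctSect}

\begin{notation}
Fix a nonprincipal ultrafilter on~$\mathbb{N}$, and write ${}^*Z$ for the ultrapower of~$Z$. Let
\begin{itemize}
\item $F={}^*K$ and $A={}^*\OO$,
\item $\bA$ be the ultrapower of the ring of adeles of~$K$ outside~$S$,
\item $\bO\subseteq\bA$ be the ultrapower of $\prod_{v\notin S}\OO_v$,
\item $\PP$ be the set of all $\varphi\in G(\OO[x_1,\dots,x_l])$ with $\varphi(0)=1$, for all $l\in\mathbb{N}$, and
\item $N=\{\,\varphi(a)\mid\varphi\in\PP,\ a\in A\,\}$.
\end{itemize}
\end{notation}

The set $\PP$ is closed under inverses, and under products in separate variables, so $N$ is a subgroup of $G(A)$. Words, degrees and generated subgroups are always meant in the ordinary sense. An \emph{internal} set is an ultraproduct of sets, and a \emph{hyperfinite} set is an ultraproduct of finite sets.

By \L o\'s's Theorem (``transfer''), we have $F\cap\bO=A$, every element of~$\bA$ has a nonzero denominator in~$A$, and $\bA=F+f\bO$ for each nonzero $f\in A$. Give $\bA$ the topology in which the sets $f\bO$ are basic neighborhoods of~$0$. Then $F$ is dense, and polynomial maps are continuous.

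The next lemma is our version of \cite[2.8 and 2.29]{Mor}.

\begin{lem}\label{Cpct}
If $N$ has finite index in $G(A)$, then some subgroup of finite index in $G(\OO)$ is a polynomial family.
\end{lem}

\begin{proof}
Enumerate the countable set~$\PP$, and let $\Phi_j\subseteq G(\OO)$ be the product of the families defined by its first $j$ members. Then $\Phi_j$ is a polynomial family, and $N$ is the increasing union of the sets ${}^*\Phi_j$. Let $g_1=1,g_2,\dots,g_l$ represent the cosets of~$N$. A countable cover of an internal set by internal sets has a finite subcover, so $G(A)=\bigcup_i{}^*\Phi_j\,g_i$ for some~$j$. Hence ${}^*\Phi_j=N$. By transfer, $\Phi_j$ is a subgroup of index~$l$.
\end{proof}

All of the elements of~$N$ that we need are produced by clearing denominators.

\begin{lem}\label{Clear}
Let $\Theta\in G(\OO[y,z])$, where $y$ and~$z$ are tuples of variables. Let $M\ge\deg\Theta$, let $e,h\in A$ be nonzero, and let $a,b$ be tuples in~$A$.
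\begin{enumerate}
\item If $\Theta(y,0)=1$, then $\Theta(a/e,\,e^Mb)\in N$.
\item If $\Theta(y,0)=\Theta(0,z)=1$, then $\Theta(h^Ma/e,\,e^Mb/h)\in N$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), every monomial of $\Theta-1$ involves~$z$. So $\Theta(y/t,t^Mz)$ is a polynomial in $y,z,t$, and it belongs to~$\PP$. In~(2), every monomial involves both $y$ and~$z$, so $\Theta(s^My/t,t^Mz/s)\in\PP$.
\end{proof}

\begin{lem}\label{NearOne}
There exist $a_0\in K^m$, with $W(a_0)=1$, and a nonzero $q_0\in\OO$, with the following property. If $f\in A$ is a nonzero nonunit, and $\gamma\in G(A)$ satisfies $\gamma\equiv1\bmod q_0f$, then
$$\gamma=W(a_0+fb/h),\quad\text{for some $b\in A^m$ and $h\in1+fA$.}$$
\end{lem}

\begin{proof}
Write a section of~$W$ near~$1$ as $\gamma\mapsto a_0+p(\gamma)/h(\gamma)$. Here $p$ and~$h$ are polynomials over~$K$ in the entries of $\gamma-1$, with constant terms $0$ and~$1$. Let $q_0$ be a common denominator of their coefficients. If $\gamma\equiv1\bmod q_0f$, then $p(\gamma)\in fA^m$ and $h(\gamma)\in1+fA$. In particular, $h(\gamma)\ne0$.
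\end{proof}

\subsection{Two results on symbols}

Let $E^+(t)$ and $E^-(t)$ be the upper and lower elementary $2\times2$ matrices. Let $\SL(2,B;\Iq)$ be the principal congruence subgroup of level~$\Iq$.

\begin{thm}[Carter--Keller--Paige]\label{CKP}
Suppose
\begin{itemize}
\item $B$ is an ultraproduct of rings of $S$-integers in number fields of degree~$\ell$ over~$\Q$,
\item $\Iq$ is a nonzero ideal of~$B$, and
\item $\chi$ is a homomorphism from $\SL(2,B;\Iq)$ to an abelian group,
\end{itemize}
such that
\begin{enumerate}
\item $\chi$ is trivial on $E^\pm(\Iq)$ and invariant under conjugation by $\SL(2,B)$, and
\item for each $g=\operatorname{diag}(y,y^{-1})$ with $0\ne y\in B$, there is a nonzero ideal $\Iq'\subseteq y^2\Iq$, such that $\chi(g\gamma g^{-1})=\chi(\gamma)$ for all $\gamma\in\SL(2,B;\Iq')$.
\end{enumerate}
Then the image of~$\chi$ has at most $2(8\ell)!$ elements.
\end{thm}

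\begin{proof}
The rings of $S$-integers satisfy the first-order axioms $\mathsf{SR}_{1\frac12}$, $\mathsf{Gen}(t,1)$ for all~$t$, and $\mathsf{Exp}(2(8\ell)!,2)$, by \cite[2.13, 3.5, 3.9]{Mor}. Hence so does~$B$. Conditions (1) and~(2) show that $\ker\chi$ satisfies the hypotheses of \cite[5.7]{Mor}; see \cite[5.1]{Mor} for the form of~(2). Therefore $\chi(\gamma)$, as a function of the first row of~$\gamma$, is a Mennicke symbol. The universal Mennicke group has order at most $2(8\ell)!$, by \cite[3.11]{Mor}.
\end{proof}

Call a homomorphism $\SL_2\to G_k$ \emph{long} if, over~$\bar k$, it is an isomorphism onto the subgroup generated by two opposite long root groups. (In a simply laced system, all roots are long.) Homology is that of abstract groups, with coefficients in~$\Z$.

\begin{thm}[{Steinberg \cite{St}, Moore \cite{Moo}, Deodhar \cite[\S\S1--2]{De}}]\label{Deodhar}
Suppose $G$ is quasi-split over a field $k\supseteq K$, and $\iota\colon\SL_2\to G_k$ is long. Then $\iota$ induces a surjection
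$$H_2\bigl(\SL(2,k)\bigr)\to H_2\bigl(G(k)\bigr).$$
\end{thm}

In other words, the kernel of the universal central extension of $G(k)$ is generated by the symbols of one long root. This is usually stated for a root of a maximally split torus. That is no restriction: the cocharacter defined by~$\iota$ is $G(k)$-conjugate to the coroot of the highest root, and it determines the image of~$\iota$.

\section{A central extension}\label{CentralSect}

\subsection{The action of adelic words}

Let $X=N\backslash G(F)$, with base point $o=N$. All actions on~$X$ are on the right.

Let $\xi\in X$, and write $\xi=o\,w(a/e)$, with $a,e\in A$. Applying \ref{Clear}(1) to $w(y)u_i(z)w(y)^{-1}$ shows that $u_i(fA)$ fixes~$\xi$, for some nonzero $f\in A$. So, for $t\in\bA$, the point $\xi\,u_i(t')$ is the same for all $t'\in F\cap(t+f\bO)$. This extends the action of $u_i(F)$ on~$X$ to an action of the additive group~$\bA$.

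\begin{notation}\
\begin{enumerate}
\item For $t\in\bA$, let $\wh u_i(t)\in\Sym(X)\times G(\bA)$ be the pair formed by this permutation and $u_i(t)$. For a word~$w$, define $\wh w$ by replacing each $u_i$ with~$\wh u_i$.
\item $\wh G$ is the group generated by all $\wh u_i(t)$.
\item $\pi\colon\wh G\to G(\bA)$ is the projection, and $C=\ker\pi$.
\end{enumerate}
\end{notation}

By (KT), the diagonal copy of $G(F)$ is a subgroup of~$\wh G$. Each $\wh u_i(\bO)$ fixes~$o$, because $u_i(A)\subseteq N$. By induction on the length of~$w$, for each $\xi\in X$ and each tuple $a$ in~$\bA$,
\begin{equation}\label{Approx}
\xi\,\wh w(a)=\xi\,w(a')\quad\text{for all $a'$ in $F$ that are close enough to $a$.}
\end{equation}
We also need a uniform version.

\begin{lem}\label{Uniform}
For each word~$w$, there is an integer $M\ge1$ with the following property. If $0\ne e\in A$, and $a,a'\in e^{-1}\bO$ satisfy $a'-a\in e^M\bO$, then $o\,\wh w(a)=o\,\wh w(a')$.
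\end{lem}

\begin{proof}
By \eqref{Approx}, we may assume $a,a'\in F$. Then $w(a')w(a)^{-1}\in N$, by \ref{Clear}(1) applied to $w(y+z)w(y)^{-1}$.
\end{proof}

\subsection{Centrality}

The corresponding step for $\SL_2$ in \cite{Mor} requires infinitely many units. Here \ref{Clear}(2) takes their place.

\begin{prop}\label{Central}
The group $C$ is central in~$\wh G$, and acts freely on~$X$.
\end{prop}

\begin{proof}
Let $c=\wh w_1(a)\in C$ and $g=w_2(b)\in G(F)$, with $b\in F$. We show that $ogc=ocg$. Choose
\begin{itemize}
\item a nonzero nonunit $e\in A$, with $ea\in\bO$ and $eb\in A$,
\item a nonzero $\delta\in\OO$, such that $\Psi(z)=W(a_0+\delta z)$ is in~$\PP$, and
\item an integer $M$ at least as large as the degrees of $w_2(y+z)w_2(y)^{-1}$ and $[w_2(y),\Psi(z)]$, where $[g,g']=gg'g^{-1}g'^{-1}$.
\end{itemize}
Let $\gamma=w_1(a')$, where $a'\in F$ is very close to~$a$. Then $ea'\in A$, and \eqref{Approx} gives
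$$oc=o\gamma\quad\text{and}\quad ogc=og\gamma.$$
Since $w_1(a)=1$, we may also assume that $\gamma\in G(A)$ and $\gamma\equiv1\bmod q_0\delta e^{M+1}$. By Lemma~\ref{NearOne},
$$\gamma=\Psi(e^{M+1}b'/h),\quad\text{with $b'\in A^m$ and $h\equiv1\bmod e^{M+1}$.}$$
So $\gamma$ has two expressions, whose denominators $e$ and~$h$ are coprime.

\medskip\noindent\emph{Step 1. We have $\gamma N\gamma^{-1}\subseteq N$.}
Let $\varphi\in\PP$, let $x$ be a tuple in~$A$, and let $M'$ be a large integer. Write $x=x_1+x_2$, with $x_1\in e^{M'}A$ and $x_2\in h^{M'}A$. Then
$$\gamma\varphi(x)\gamma^{-1}=\bigl(\gamma\,\varphi(x_2+x_1)\varphi(x_2)^{-1}\gamma^{-1}\bigr)\bigl(\gamma\,\varphi(x_2)\gamma^{-1}\bigr).$$
The first factor is in~$N$, by \ref{Clear}(1) with denominator~$e$, applied to
$$w_1(y)\,\varphi(y'+z)\,\varphi(y')^{-1}\,w_1(y)^{-1}.$$
The second is in~$N$, by \ref{Clear}(1) with denominator~$h$, applied to $\Psi(y)\varphi(z)\Psi(y)^{-1}$.

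\medskip\noindent\emph{Step 2. We have $[g,\gamma]\in N$.}
Let $g'=w_2(h^Mb)$. Since $h^Mb-b\in e^MA$, the element $\nu=g'g^{-1}$ is in~$N$, by \ref{Clear}(1). By \ref{Clear}(2),
$$[g',\gamma]=\bigl[\,w_2\bigl(h^M(eb)/e\bigr),\ \Psi\bigl(e^M(eb')/h\bigr)\,\bigr]\in N.$$
Hence $[g,\gamma]=\nu^{-1}\,[g',\gamma]\,\gamma\nu\gamma^{-1}\in N$, by Step~1.

\medskip
Step~2 says $og\gamma=o\gamma g$, that is, $ogc=ocg$. This holds for every $g\in G(F)$, and $G(F)$ is transitive on~$X$. So the permutation~$c$ commutes with $G(F)$. By \eqref{Approx}, it commutes with~$\wh G$. If $c$ fixes one point, then it fixes every point, so $c=1$.
\end{proof}

For an idempotent $\eps\in\bA$, let $\wh G_\eps$ be the subgroup generated by the $\wh u_i(\eps\bA)$.

\begin{cor}\label{Commute}
The group $\wh G_\eps$ is perfect, and commutes with $\wh G_{1-\eps}$. In particular, $\wh w(a)=\wh w(\eps a)\,\wh w\bigl((1-\eps)a\bigr)$ for every word~$w$.
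\end{cor}

\begin{proof}
Write $g=\lambda(2)=W(b)$, with $b\in K^m$, and let $g_\eps=\wh W(\eps b)$. If $Y_i\in\g_j$, then
$$[g,\wh u_i(t)]=\wh u_i\bigl((2^j-1)t\bigr)$$
for $t\in F$, and hence for $t\in\bA$, by \eqref{Approx}. For $t\in\eps\bA$, the image of this equation under~$\pi$ is unchanged if $g$ is replaced by~$g_\eps$. So $\pi(\wh G_\eps)$ is perfect.

Since $C$ is central, commutators define a bimultiplicative map
$$\pi(\wh G_\eps)\times\pi(\wh G_{1-\eps})\to C.$$
It is trivial, because the first factor is perfect. So $\wh G_\eps$ commutes with $\wh G_{1-\eps}$. Now $g=g_\eps g_{1-\eps}$, so $[g_\eps,\wh u_i(t)]=\wh u_i((2^j-1)t)$ for $t\in\eps\bA$. Thus $\wh G_\eps$ is perfect.
\end{proof}

\section{Bounding the kernel}\label{SL2Sect}

\subsection{Subgroups of type $\SL_2$}

A long root subgroup of~$G$ need not be defined over~$K$. We use products of several of them that are permuted by the Galois group. Let $r$ be the absolute rank of~$G$.

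\begin{defn}
Let $L$ be an \'etale algebra over a field $k\supseteq K$. A homomorphism $\eta\colon\Res_{L/k}\SL_2\to G_k$ is \emph{adapted} if
$$\eta\bigl(E^\pm(t)\bigr)=\exp Y^\pm(t),\quad\text{for $k$-linear maps $Y^\pm\colon L\to\g_{\pm d}\otimes k$.}$$
\end{defn}

\begin{lem}\label{Enough}
Let $V$ be a finite set of places outside $S\cup T$. There exist
\begin{itemize}
\item an \'etale $K$-algebra $L$ of degree at most~$r$,
\item an adapted homomorphism $\eta\colon\Res_{L/K}\SL_2\to G$, and
\item for each $v\in V$, a direct factor $K_v$ of $L\otimes K_v$,
\end{itemize}
such that each of the resulting homomorphisms $\SL_2\to G_{K_v}$ is long.
\end{lem}

\begin{proof}
Let $Z$ be the centralizer of~$\lambda$, and let $\mathfrak p=\g_d\oplus\g_{-d}$. The algebra $\g_0\oplus\mathfrak p$ is reductive, and $\g_0\oplus\g_d$ is a parabolic subalgebra with abelian nilradical. We recall a standard fact about this situation (\cite[Ch.~VIII, \S7]{He}, \cite[\S2]{RRS}, \cite{KR}). Over an algebraically closed field, fix a maximal torus and a Borel subgroup for which $\lambda$ is dominant. Then there are strongly orthogonal long roots $\beta_1,\dots,\beta_l$ of~$\g_d$, where $\beta_1$ is the highest root, such that
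$$\mathfrak c=\bigoplus_i(\g_{\beta_i}\oplus\g_{-\beta_i})$$
contains a Cartan subspace of~$\mathfrak p$. In particular, $Z\cdot\mathfrak c$ is dense in~$\mathfrak p$. Note that $l\le r$.

Let $(e_i,h_i,f_i)$ be an $\mathfrak{sl}_2$-triple for~$\beta_i$. Suppose $x=\sum a_ie_i$ and $y=\sum b_if_i$, where the numbers $\rho_i=2a_ib_i$ are distinct and nonzero. Then $\ad[x,y]$ multiplies $e_i$ by~$\rho_i$ and $f_i$ by~$-\rho_i$. Therefore:
\begin{itemize}
\item the Lie algebra $\mathfrak h$ generated by $x$ and~$y$ is the direct sum of $l$ long root copies of $\mathfrak{sl}_2$, and
\item the minimal polynomial $P$ of $\ad[x,y]$ on the cyclic subspace of~$x$ has $l$ simple roots, which index the simple ideals of~$\mathfrak h$.
\end{itemize}
The $Z$-conjugates of such pairs $(x,y)$ form a dense constructible set. By intersecting the Galois conjugates of its interior, we obtain a dense, open, $Z$-invariant subset $\Omega\subseteq\mathfrak p$ that is defined over~$K$. The coefficients of~$P$ are regular functions on~$\Omega$.

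Let $v\in V$. Since $G$ is quasi-split over~$K_v$, we may choose the torus and the Borel subgroup over~$K_v$. Then the copy $\mathfrak s$ of $\mathfrak{sl}_2$ belonging to the highest root is defined over~$K_v$. Consider the sum of $\mathfrak s\cap\mathfrak p$ and the centralizer of $\mathfrak s$ in~$\mathfrak p$. This $K_v$-subspace contains~$\mathfrak c$, so it meets~$\Omega$. Hence it has a $K_v$-point in~$\Omega$ whose components in $\g_{\pm\beta_1}$ are nonzero. For that point, $\mathfrak h$ projects onto~$\mathfrak s$. The one simple ideal outside the kernel is defined over~$K_v$, so $P$ has a root in~$K_v$.

The root is simple, so it persists at nearby points. By weak approximation, there is $(x,y)\in\Omega(K)$ such that $P$ has a root in~$K_v$ for every $v\in V$. Let $L=K[t]/(P)$. In the ideal belonging to a root~$\rho$, the components of $x$ and $2y/\rho$ are the nilpotent members of an $\mathfrak{sl}_2$-triple. The Galois group permutes these triples as it permutes the roots. So they define a $K$-isomorphism $\mathfrak{sl}_2(L)\to\mathfrak h$, which integrates to the required~$\eta$.
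\end{proof}

\subsection{The contribution of one subgroup}

Let $L$ be a finite field extension of~$F$, and let $\eta\colon\Res_{L/F}\SL_2\to G_F$ be adapted. Put $\bA_L=L\otimes_F\bA$. Write $Y^\pm(t)=\sum y_i^\pm(t)Y_i$, and define
$$\wh E^\pm(t)=\Bigl(\,\prod_i\wh u_i\bigl(y_i^\pm(t)\bigr),\ E^\pm(t)\Bigr)\in\wh G\times\SL(2,\bA_L),\qquad t\in\bA_L.$$
Since $\g_{\pm d}$ is abelian, the first coordinate lies over $\eta(E^\pm(t))$, and \eqref{Approx} shows that $\wh E^\pm$ is additive. Let $H$ be the group that these elements generate. It acts on~$X$ through~$\wh G$, and it contains $\SL(2,L)$, embedded by $\gamma\mapsto(\eta(\gamma),\gamma)$. The kernel $C_\eta$ of the projection $H\to\SL(2,\bA_L)$ is a subgroup of~$C$, so it is central in~$H$.

\begin{prop}\label{OneSubgroup}
We have $\#C_\eta\le2(8\ell)!$, where $\ell=[L:F]\,[K:\Q]$.
\end{prop}

\begin{proof}
The field $L$ is an ultraproduct of number fields of degree~$\ell$. Let $B$ be the ultraproduct of their rings of $S$-integers, and let $\mathbf B\subseteq\bA_L$ be the ultraproduct of the profinite completions of those rings. Then $\mathbf B$ has stable range one. Consequently, each element of $\SL(2,\mathbf B)$ is a product of four elementary matrices, and $\SL(2,\mathbf B;q\mathbf B)$ is the normal closure of $E^\pm(q\mathbf B)$ \cite[2.14]{Mor}.

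For nonzero $q\in A$, let $\Lambda_q$ be the subgroup generated by all $\kappa\,\wh E^\pm(t)\,\kappa^{-1}$, where $t\in q\mathbf B$ and $\kappa\in H$ lies over $\SL(2,\mathbf B)$. It projects onto $\SL(2,\mathbf B;q\mathbf B)$.

\medskip\noindent\emph{Step 1. Each $\xi\in X$ is fixed by some~$\Lambda_q$.}
Write $\xi=o\,W(b)$, with $b\in F^m$. Choose a nonzero $e\in A$, such that $eb\in A^m$ and $e\,y_i^\pm(\mathbf B)\subseteq\bO$ for all~$i$. Because $C_\eta$ is central, we may assume that $\kappa$ is a product of four elements of $\wh E^\pm(\mathbf B)$. Then
$$\xi\,\kappa\,\wh E^\pm(t)\,\kappa^{-1}=o\,\wh w(a),$$
where $w$ is one of finitely many words and $a\in e^{-1}\bO$. Let $M$ be large enough for all of these words in Lemma~\ref{Uniform}. If $t\in e^{M+1}\mathbf B$, then replacing $t$ by~$0$ changes $a$ by an element of $e^M\bO$. So we may take $q=e^{M+1}$.

\medskip\noindent\emph{Step 2. Construction of a homomorphism onto~$C_\eta$.}
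Fix $q$ such that $\Lambda_q$ fixes~$o$, and let $\Iq=qB$. Each $\gamma\in\SL(2,B;\Iq)$ can be written in~$H$ as $\gamma=\mu\,\chi(\gamma)$, with $\mu\in\Lambda_q$ and $\chi(\gamma)\in C_\eta$. Since $C$ acts freely, $\chi(\gamma)$ is determined by the equation $o\gamma=o\chi(\gamma)$. Since $C_\eta$ is central, $\chi$ is a homomorphism.

Given $c\in C_\eta$, write it as a product of elements $\wh E^\pm(t_j)$, and replace each $t_j$ by a nearby element of~$L$. This yields $\gamma\in\SL(2,B;\Iq)$ with $o\gamma=oc$. So $\chi$ is surjective.

\medskip\noindent\emph{Step 3. Theorem~\ref{CKP} applies to~$\chi$.}
Condition~(1) holds because $\Lambda_q$ contains $\wh E^\pm(\Iq)$ and is normalized by $\SL(2,B)$. Let $g$ and~$y$ be as in~(2). By Step~1, there is a nonzero $q'\in qA\cap y^2\Iq$, such that $\Lambda_{q'}$ fixes~$og$. For $\gamma\in\SL(2,B;q'B)$, we have $\gamma=\mu\,\chi(\gamma)$ with $\mu\in\Lambda_{q'}$. Therefore
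$$o\,g\gamma g^{-1}=o\,g\mu g^{-1}\chi(\gamma)=o\,\chi(\gamma),$$
so $\chi(g\gamma g^{-1})=\chi(\gamma)$.
\end{proof}

\subsection{Finiteness outside $T$}

For a hyperfinite set~$V$ of places, let $\eps_V\in\bA$ be its characteristic function. Let $C_V=C\cap\wh G_{\eps_V}$, and let $C'$ be the union of the~$C_V$ over all hyperfinite~$V$ that are disjoint from $S\cup T$.

\begin{prop}\label{Finite}
The group $C'$ is finite.
\end{prop}

\begin{proof}
The union is directed, so it suffices to bound $\#C_V$ independently of~$V$. Let $R=\eps_V\bA$. The transfer of Lemma~\ref{Enough} provides
\begin{itemize}
\item fields $L_1,\dots,L_p$, of total degree at most~$r$ over~$F$,
\item adapted homomorphisms $\eta_j\colon\Res_{L_j/F}\SL_2\to G_F$, and
\item a decomposition $R=R_1\times\dots\times R_p$, with $R_j$ a direct factor of~$\bA_{L_j}$.
\end{itemize}
These define a homomorphism $\iota\colon\SL_2\to G_R$.

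The ring $R$ is an ultraproduct of finite products of fields, so it is von Neumann regular. Each residue field $k=R/\mathfrak m$ is therefore the direct limit of the rings $\eps R$, over the idempotents $\eps\notin\mathfrak m$. Borel subgroups and long homomorphisms are the points of two fixed $K$-varieties. The first has an $R$-point, and $\iota$ is an $R$-point of the second. So $G_k$ is quasi-split and $\iota_k$ is long.

By Lemma~\ref{Sections}(1) and transfer, $\pi(\wh G_\eps)=G(\eps R)$ for every idempotent $\eps\in R$. These groups are perfect, by Corollary~\ref{Commute}.

Let $z\in H_2(G(R))$. Homology commutes with direct limits. So Theorem~\ref{Deodhar} shows that, for each~$\mathfrak m$, there is an idempotent $\eps\notin\mathfrak m$, such that the projection of~$z$ to $H_2(G(\eps R))$ comes from $H_2(\SL(2,\eps R))$. This property passes to smaller idempotents, and $\operatorname{Spec}R$ is compact. Hence the identity of~$R$ is a finite sum of orthogonal idempotents with this property, each lying in some~$R_j$. Because the factors $G(\eps R)$ are perfect, the K\"unneth formula shows that $z$ is the sum of its projections. We conclude that the images of the groups $H_2(\SL(2,R_j))$ generate $H_2(G(R))$.

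Now $\wh G_{\eps_V}$ is a perfect central extension of $G(R)$ with kernel~$C_V$. So the associated map $H_2(G(R))\to C_V$ is surjective. The group $\SL(2,R_j)$ is generated by elementary matrices. Its preimage in the group~$H$ built from~$\eta_j$ is thus a central extension with kernel $C_{\eta_j}$, and this extension maps to~$\wh G$ compatibly with~$\iota$. By naturality, $H_2(\SL(2,R_j))$ is sent into~$C_{\eta_j}$. Hence $C_V\subseteq C_{\eta_1}\cdots C_{\eta_p}$, and Proposition~\ref{OneSubgroup} gives
$$\#C_V\le\bigl(2\,(8r[K:\Q])!\bigr)^r.\qedhere$$
\end{proof}

\section{Parametrization of arithmetic groups}\label{MainSect}

\subsection{Proof of Theorem~\ref{Main}}\label{ProofSect}

\begin{prop}\label{Index}
The subgroup $N$ has finite index in $G(A)$.
\end{prop}

\begin{proof}
Let $a_0$ and~$q_0$ be as in Lemma~\ref{NearOne}, and let $M$ be the integer that Lemma~\ref{Uniform} assigns to~$W$. Choose a nonzero nonunit $e\in\OO$ that lies in every prime of~$T$, with $ea_0\in\OO^m$. Put $c_0=\wh W(\eps_Ta_0)\in C$.

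The elements $\gamma\equiv1\bmod q_0e^M$ form a subgroup of finite index in $G(A)$. By Proposition~\ref{Finite}, it suffices to show that $o\gamma\in o\,C'c_0$ for each such~$\gamma$.

Write $\gamma=W(a)$, where $a=a_0+e^Mb/h$ and $h\equiv1\bmod e^M$. Let $V$ be the hyperfinite set of places outside $S\cup T$ at which $a$ is not integral. Let $\eps=1-\eps_T-\eps_V$. By Corollary~\ref{Commute},
$$\gamma=\wh W(\eps_Ta)\,\wh W(\eps a)\,\wh W(\eps_Va)\quad\text{in $\wh G$.}$$
We treat the three factors in turn.
\begin{itemize}
\item Since $h$ is a unit at the places of~$T$, we have $\eps_T(a-a_0)\in e^M\bO$. So $o\,\wh W(\eps_Ta)=oc_0$, by Lemma~\ref{Uniform}.
\item Since $\eps a\in\bO$, the second factor fixes~$o$.
\item Since $\gamma$ is integral, Lemma~\ref{Sections}(2) gives $a'\in\eps_V\bO$ with $W(a')=W(\eps_Va)$. So $\wh W(\eps_Va)=\wh W(a')\,c$, where $c\in C_V$ and $\wh W(a')$ fixes~$o$.
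\end{itemize}
Because $c_0$ is central, we obtain $o\gamma=o\,c\,c_0$.
\end{proof}

The next lemma lets us combine finitely many cosets into one polynomial image.

\begin{lem}\label{Join}
Suppose $\varphi\colon K^m\to K^n$ is a polynomial map, and $b_0,\dots,b_l\in K^m$ satisfy $\varphi(b_j)\in\OO^n$. Then there is a polynomial image that contains every $\varphi(b_j)$ and is contained in $\varphi(K^m)\cap\OO^n$.
\end{lem}

\begin{proof}
For a positive integer~$M$, let
$$b(t)=b_0+\sum_{j=1}^l\Bigl(t_j^M\prod_{i<j}(1-t_i^M)\Bigr)(b_j-b_0).$$
Each $b_j$ is a value of~$b$ on~$\OO^l$. If $v\notin S$ is a place at which $\varphi$ and all $b_j$ are integral, then $\varphi(b(t))$ is $v$-integral for all $t\in\OO^l$. Only finitely many places $v\notin S$ remain. If $M$ is large and sufficiently divisible, then at each of them, the $M$th power of every element of~$\OO$ is close to $0$ or to~$1$. So $b(t)$ is $v$-adically close to some~$b_j$, and $\varphi(b(t))$ is again $v$-integral.
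\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Main}]
By Proposition~\ref{Index} and Lemma~\ref{Cpct}, some subgroup $\Gamma_0$ of finite index in $G(\OO)$ is a polynomial family.

(1) For nonzero $q\in\OO$, apply this to the embedding
\begin{equation}\label{Embed}
g\mapsto\begin{bmatrix}g&(g-1)/q\\0&1\end{bmatrix},
\end{equation}
whose integer points form the principal congruence subgroup of level~$q$.

(2) We have $G(K)=W(K^m)$. So Lemma~\ref{Join} gives a polynomial image $\Phi\subseteq G(\OO)$ that meets every coset of~$\Gamma_0$. Then $G(\OO)=\Gamma_0\Phi$.
\end{proof}

\subsection{Lattices of rank one}

From here on, all parameters range over~$\Z$.

\begin{cor}\label{OverZ}
Suppose the $\Q$-group $G\subseteq\SL_n$ is a product of groups $\Res_{K/\Q}G'$, where each $G'$ satisfies the hypotheses of Theorem~\ref{Main}. Then $G(\Q)=\varphi(\Q^m)$ for some polynomial map~$\varphi$, and $G(\Z)$ is a polynomial image.
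\end{cor}

\begin{proof}
The first assertion follows from Lemma~\ref{Sections}(1). Let $\OO_K$ be the ring of integers of~$K$, which is a free $\Z$-module of finite rank. The group $G(\Z)$ contains, with finite index, a product of congruence subgroups of the groups $G'(\OO_K)$. By \ref{Main}(1), it has a subgroup of finite index that is a polynomial image. Now apply Lemma~\ref{Join}, as in the proof of \ref{Main}(2).
\end{proof}

The following fact is well known.

\begin{lem}\label{Aniso}
If $G\subseteq\SL_n$ is semisimple and anisotropic over~$K$, then every polynomial map to~$G$ that is defined over~$K$ is constant.
\end{lem}

\begin{proof}
Suppose $\varphi\in G(K[t])$ is not constant. Let $Yt^e$ be the leading term of $\varphi'\varphi^{-1}\in\g[t]$. By induction, $\varphi^{(j)}\varphi^{-1}$ is $Y^jt^{je}$ plus terms of degree less than~$je$. It vanishes for large~$j$. So $Y$ is a nonzero nilpotent element of~$\g$, which contradicts anisotropy.
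\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{RankOne}]
The group $G(\Z)$ is an infinite lattice, and it is cocompact if and only if $G$ is anisotropic over~$\Q$ \cite{BHC}. In that case, Lemma~\ref{Aniso} shows that it is not a polynomial image.

Otherwise, write $G=\Res_{K/\Q}G'$, with $G'$ absolutely almost simple and isotropic. Each archimedean place of~$K$ contributes to the real rank. So either $K$ is imaginary quadratic and $G'=\SL_2$, or $K=\Q$. In the second case, the Tits indices over $\Q$ and~$\R$ have the same distinguished vertices. The classification \cite{Ti} then shows that $G$ is the spin group of an isotropic quadratic form, the special unitary group of an isotropic hermitian form over a quadratic field or a quaternion algebra, or a group of type~$F_4$. These all satisfy (KT), by \ref{KTRem}(1), so Corollary~\ref{OverZ} applies.
\end{proof}

\section{Parametrization of quadrics}\label{QuadSect}

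\begin{proof}[\bf Proof of Theorem~\ref{Quad}]
(1) The leading coefficient of a nonconstant polynomial curve in $\{f=0\}$ is a nontrivial zero of~$Q$. So, if $Q$ is anisotropic, then each polynomial family in~$\Sigma$ is a single point. This proves necessity. Finite sets are clearly finite unions of families.

Assume $Q$ is isotropic, and write $f(x)=Q(x+x_0)-c$, with $x_0\in\Q^n$ and $c\in\Q$. By the observation after Definition~\ref{FamilyDefn}, it suffices to show that
$$\Sigma'=\{\,x\in x_0+\Z^n\mid Q(x)=c\,\}$$
is a finite union of polynomial images. If $n=2$, then $Q$ is a product of two rational linear forms. So $\Sigma'$ is either finite or a union of at most two arithmetic progressions.

Let $n\ge3$ and $G=\Spin(Q)$. If $n\ne4$, then $G$ satisfies the hypotheses of Theorem~\ref{Main}. If $n=4$, then $G=\Res_{L/\Q}\SL_2$ for an \'etale quadratic algebra~$L$. Using \eqref{Embed}, choose an embedding for which $\Gamma=G(\Z)$ preserves both $\Z^n$ and $x_0+\Z^n$. By Corollary~\ref{OverZ}, $\Gamma$ is a polynomial image.
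\begin{itemize}
\item If $c\ne0$, then the quadric is a closed orbit of~$G$. So $\Sigma'$ is a finite union of $\Gamma$-orbits \cite[Thm.~6.9]{BHC}.
\item If $c=0$, then $\Gamma$ has finitely many orbits on the set of rational isotropic lines \cite[15.6]{Bo}. Each such line meets $x_0+\Z^n$ in an arithmetic progression, or not at all. So $\Sigma'$ is a finite union of sets $\Gamma\cdot(a+\Z b)$.
\end{itemize}
In both cases, each of the finitely many pieces is a polynomial image.

(2) Now $\Sigma=\bigcup_{j=0}^l\Z\cdot\Gamma y_j$, for finitely many primitive isotropic vectors~$y_j$. Write $G(\Q)=\varphi(\Q^m)$, as in Corollary~\ref{OverZ}. This group is transitive on the rational isotropic lines. So the polynomial map $(s,t)\mapsto s\,\varphi(t)y_0$, whose values are zeros of~$Q$, takes each $y_j$ as a value at a rational point. Lemma~\ref{Join} gives a polynomial image $\Phi\subseteq\Sigma$ that contains every~$y_j$. Then $\Sigma=\Z\cdot\Gamma\Phi$.
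\end{proof}

\begin{rem}
Equations with a degenerate quadratic part reduce to Theorem~\ref{Quad}. After a unimodular substitution, $f=f_0(x_1,\dots,x_j)+bx_{j+1}$, where $f_0$ has a nondegenerate quadratic part. If $b=0$, then the solution set is the product of $\Z^{n-j}$ with the solution set of~$f_0$. If $b\ne0$, then solving for $x_{j+1}$ on each residue class modulo~$b$ gives finitely many polynomial families.
\end{rem}

\begin{thebibliography}{BHC}

\bibitem[AM]{AM} N.~Avni and C.~Meiri, \emph{Bounded generation for $\SL_n(\Lambda)$}, arXiv:2504.15383.

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor, and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem[Bo]{Bo} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, Paris, 1969.

\bibitem[BHC]{BHC} A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. \textbf{75} (1962), 485--535.

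\bibitem[BT]{BT} A.~Borel and J.~Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. \textbf{97} (1973), 499--571.

\bibitem[De]{De} V.~V.~Deodhar, \emph{On central extensions of rational points of algebraic groups}, Amer. J. Math. \textbf{100} (1978), 303--386.

\bibitem[ER]{ER} I.~V.~Erovenko and A.~S.~Rapinchuk, \emph{Bounded generation of $S$-arithmetic subgroups of isotropic orthogonal groups over number fields}, J. Number Theory \textbf{119} (2006), 28--48.

\bibitem[FV1]{FV1} S.~Frisch and L.~Vaserstein, \emph{Parametrization of Pythagorean triples by a single triple of polynomials}, J. Pure Appl. Algebra \textbf{212} (2008), 271--274.

\bibitem[FV2]{FV2} S.~Frisch and L.~Vaserstein, \emph{Polynomial parametrization of Pythagorean quadruples, quintuples and sextuples}, J. Pure Appl. Algebra \textbf{216} (2012), 184--191.

\bibitem[Gi]{Gi} P.~Gille, \emph{Le probl\`eme de Kneser--Tits}, S\'em. Bourbaki, Exp.~983, Ast\'erisque \textbf{326} (2009), 39--81.

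\bibitem[He]{He} S.~Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, New York, 1978.

\bibitem[KR]{KR} B.~Kostant and S.~Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. \textbf{93} (1971), 753--809.

\bibitem[LN]{LN} M.~Larsen and D.~Q.~N.~Nguyen, \emph{Polynomial parametrization for $\SL_2$ over quadratic number rings}, Int. Math. Res. Not. (2021).

\bibitem[Moo]{Moo} C.~C.~Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES \textbf{35} (1968), 5--70.

\bibitem[Mor]{Mor} D.~W.~Morris, \emph{Bounded generation of $\SL(n,A)$ (after D.~Carter, G.~Keller, and E.~Paige)}, New York J. Math. \textbf{13} (2007), 383--421; arXiv:math/0503083.

\bibitem[Ng]{Ng} D.~Q.~N.~Nguyen, \emph{Polynomial parametrization of $\SL_2$ over global function field rings}, arXiv:2610.12705.

\bibitem[PlR]{PlR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, Boston, 1994.

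\bibitem[PrR]{PrR} G.~Prasad and M.~S.~Raghunathan, \emph{On the congruence subgroup problem: determination of the ``metaplectic kernel''}, Invent. Math. \textbf{71} (1983), 21--42.

\bibitem[Qu]{Qu} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem[RRS]{RRS} R.~Richardson, G.~R\"ohrle, and R.~Steinberg, \emph{Parabolic subgroups with abelian unipotent radical}, Invent. Math. \textbf{110} (1992), 649--671.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. \textbf{92} (1970), 489--527.

\bibitem[Sk]{Sk} T.~Skolem, \emph{Diophantische Gleichungen}, Springer, Berlin, 1938.

\bibitem[St]{St} R.~Steinberg, \emph{G\'en\'erateurs, relations et rev\^etements de groupes alg\'ebriques}, Colloq. Th\'eorie des Groupes Alg\'ebriques (Bruxelles, 1962), 113--127.

\bibitem[Su]{Su} A.~A.~Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR-Izv. \textbf{11} (1977),221--238.

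\bibitem[Ta]{Ta} O.~I.~Tavgen, \emph{Bounded generation of Chevalley groups over rings of algebraic $S$-integers}, Math. USSR-Izv. \textbf{36} (1991), 101--128.

\bibitem[Ti]{Ti} J.~Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. \textbf{9}, Amer. Math. Soc., 1966, 33--62.

\bibitem[Va]{Va} L.~Vaserstein, \emph{Polynomial parametrization for the solutions of Diophantine equations and arithmetic groups}, Ann. of Math. \textbf{171} (2010), 979--1009.

\bibitem[Za]{Za} U.~Zannier, \emph{Remarks on a question of Skolem about the integer solutions of $x_1x_2-x_3x_4=1$}, Acta Arith. \textbf{78} (1996), 153--164.

\end{thebibliography}
\end{document}
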